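\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathsf K}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sW}{\mathsf W}
\newcommand{\norm}[1]{\lVert#1\rVert}
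\newcommand{\ip}[1]{\langle#1\rangle}

\title{Polynomial-Size Semidefinite Programs\\ Cannot Beat Cheeger's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a graph with a cut of expansion $\varphi$, Cheeger's inequality finds a cut of expansion $O(\sqrt\varphi)$. Raghavendra, Steurer and Tulsiani showed that, under the Small-Set Expansion Hypothesis, this loss is unavoidable for \textsc{Balanced Separator}. They deduced it from a stronger hardness result: a graph that splits into $q$ non-expanding parts cannot be told apart from one that expands like Gaussian space.

We prove these lower bounds with no complexity assumption, for every constant level of the sum-of-squares hierarchy and for every semidefinite relaxation of polynomial size. For all $\e$, $q$ and $\ell$, we construct a graph in which every set expands essentially as in the Gaussian graph with correlation $1-\e$, while level $\ell$ of the hierarchy admits a partition into $q$ equal parts of expansion at most $2\e$. The gap does not deteriorate with $\ell$. It follows that Cheeger's inequality and the $O(\sqrt{\e\log(1/\delta)})$ bound for sets of volume $\delta$ are optimal for these relaxations. It also follows that constant levels of the hierarchy fail on affine unique games over small-set expanders. The hypothesis itself, which asserts \textsf{NP}-hardness, remains open.

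The main ingredient is a way to enlarge the volume of a pseudo-solution by an arbitrary factor, at a cost in degree that does not depend on that factor.
\end{abstract}

\tableofcontents

\section{Introduction}

How well can one find a sparse cut in a graph? For a regular graph $G=(V,E)$ and a set $S\subseteq V$, let $\mu(S)=|S|/|V|$, and let the \emph{expansion} $\Phi_G(S)$ be the probability that a random edge at a random vertex of $S$ leaves $S$. The \emph{conductance} of $G$ is the least expansion of a set with $\mu(S)\le1/2$.

If the conductance is $\varphi$, the discrete Cheeger inequality \cite{AM85,Alo86} produces a set of expansion at most $2\sqrt\varphi$ from a single eigenvector. The algorithms of Leighton and Rao \cite{LR99} and of Arora, Rao and Vazirani \cite{ARV09} do better when $\varphi$ decreases with the size of the graph. For constant $\varphi$, no polynomial-time algorithm is known to improve on the order $\sqrt\varphi$.

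\paragraph{Small-set expansion.}
The picture for small sets is similar. If a set of volume $\delta$ has expansion $\e$, Raghavendra, Steurer and Tetali \cite{RST10} find a set of volume $O(\delta)$ and expansion $O(\sqrt{\e\log(1/\delta)})$. The \emph{Small-Set Expansion Hypothesis} \cite{RS10} states that for every $\eta>0$ there is a $\delta>0$ for which the following problem is \textsf{NP}-hard: decide whether some set of volume $\delta$ has expansion at most $\eta$, or all such sets have expansion at least $1-\eta$.

Raghavendra, Steurer and Tulsiani \cite{RST12} showed that this hypothesis accounts for both square roots. It implies that graphs with a partition into $q$ equal parts of expansion about $\e$ are hard to distinguish from graphs with the expansion profile of a Gaussian noise graph.

Proofs of the Unique Games Conjecture \cite{Ope26a} and of constant-factor hardness for uniform \textsc{Sparsest Cut} \cite{Ope26b} have recently been announced, and Bonnet \cite{Bon26} has extended the latter to \textsc{Min Bisection}. These results reach every constant ratio by taking the optimum small enough. They do not give a gap of $\varphi$ versus $\sqrt\varphi$, and the hypothesis is still open.

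\paragraph{Semidefinite relaxations.}
The natural way to try to beat these bounds is to use a larger semidefinite program. Quotients of the noisy hypercube give strong integrality gaps for the basic relaxations and for some of their strengthenings \cite{KV05,DKSV06,RS09,KS09,BGH+15}. But those graphs expand because of a hypercontractive inequality, and Barak et al.\ \cite{BBH+12} showed that it has a sum-of-squares proof of degree four. See also O'Donnell and Zhou \cite{OZ13}. More generally, Bafna et al.\ \cite{BBK+21} solve affine unique games on every graph whose small-set expansion has a low-degree certificate of this kind. In the other direction, Guruswami, Sinop and Zhou \cite{GSZ14} proved a sum-of-squares gap of a fixed constant factor for \textsc{Balanced Separator}.

This left open whether a fixed level of the hierarchy improves on Cheeger's inequality.

\subsection{Results (Informal Description)}

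We show that no fixed level does.

\begin{theorem*}[Main Theorem, Informal]
No constant level of the sum-of-squares hierarchy, and no semidefinite relaxation of polynomial size, distinguishes graphs that split into $q$ equal parts of expansion $O(\e)$ from graphs in which all sets expand as in the Gaussian graph with correlation $1-\e$.
\end{theorem*}

The parameters match those that \cite{RST12} obtain from the hypothesis. For $q=2$ we get graphs of conductance at least $\sqrt\varphi/4$ in which the hierarchy sees a bisection of expansion $\varphi$. For large $q$ we get the gap in the Small-Set Expansion Hypothesis, with the volume $\delta$ fixed before the level is chosen.

These are lower bounds for relaxations. We do not prove \textsf{NP}-hardness, and we make no attempt to let the level grow quickly with the size of the graph.

\section{Preliminaries}

\paragraph{Graphs.}
A graph $G$ is a symmetric probability distribution on pairs of vertices, and $\mu$ is its marginal. It is regular if $\mu$ is uniform. We identify $G$ with its random walk operator on $L_2(\mu)$. We write $\partial_G(S)=\Pr_{ij\sim G}[i\in S,\,j\notin S]$ and $\Phi_G(S)=\partial_G(S)/\mu(S)$. On any probability space, $T_\rho f=\rho f+(1-\rho)\E f$.

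\paragraph{Gaussian graphs.}
Let $Z,Z'$ be standard Gaussians with correlation $\rho\in[0,1]$. Put $\Gamma_\rho(\mu)=\Pr[Z\ge t,\,Z'\ge t]$, where $\Pr[Z\ge t]=\mu$. Borell's theorem \cite{Bor85} states that $\ip{f,U_\rho f}\le\Gamma_\rho(\E f)$ for every $[0,1]$-valued function $f$ on Gaussian space, where $U_\rho$ is the Gaussian noise operator. The Gaussian expansion profile is
\[
 \Phi^*_\e(\mu)=1-\Gamma_{1-\e}(\mu)/\mu .
\]

\begin{fact}\label{fact:profile}
For $\mu\le1/2$ and $t$ as above, $\Phi^*_\e(\mu)\ge\sqrt{2\e}/\pi$ and $\Phi^*_\e(\mu)\ge\Pr\big[|Z|\le t\sqrt{\e/2}\,\big]$.
\end{fact}

\begin{proof}
We have $\Gamma_{1-\e}'(\mu)=2\Pr[Z\ge t\sqrt{\e/(2-\e)}]$, so $\Gamma_{1-\e}$ is convex. It vanishes at $0$. Hence $\Gamma_{1-\e}(\mu)/\mu$ is at most $\Gamma'_{1-\e}(\mu)$, and also at most $2\Gamma_{1-\e}(1/2)=1-\arccos(1-\e)/\pi$.
\end{proof}

\paragraph{Pseudo-distributions.}
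Consider labelings $Y\colon V\to\Sigma$ by a finite alphabet. A real function of $Y$ has \emph{degree} at most $\ell$ if it is a sum of functions that each depend on at most $\ell$ labels. A \emph{level-$\ell$ pseudo-distribution} is a linear functional $\pE$ on the functions of degree at most $2\ell$, with $\pE1=1$ and $\pE f^2\ge0$ for all $f$ of degree at most $\ell$. It induces a true distribution on any $\ell$ labels.

Take $\Sigma=\Z_q$ and let $S_t=Y^{-1}(t)$. We call $\pE$ a \emph{level-$\ell$ partition into $q$ equal parts} if $\pE[(\mu(S_t)-1/q)f]=0$ for all $t$ and all $f$ of degree less than $2\ell$. Its \emph{expansion} is $\max_t\, q\,\pE\,\partial_G(S_t)$.

\paragraph{Semidefinite relaxations.}
A \emph{semidefinite relaxation of size $s$} on $n$ vertices is a set $\cK\subseteq\R^{n\times n}$ with two properties. It contains $xx^{\mathsf T}$ for every $x\in\{0,1\}^n$, and it is an affine image of an affine slice of the cone of $s\times s$ positive semidefinite matrices. For a graph $G$ on $[n]$, possibly with isolated vertices, and for $X\in\cK$, put
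\[
 \partial_G(X)=\E_{ij\sim G}[X_{ii}-X_{ij}],\qquad
 \mu_G(X)=\E_{i\sim\mu}X_{ii},\qquad
 \mu^{(2)}_G(X)=\E_{i,j\sim\mu}X_{ij}.
\]
For $X=\one_S\one_S^{\mathsf T}$ these are $\partial_G(S)$, $\mu(S)$ and $\mu(S)^2$. This is the usual model of extended formulations \cite{LRS15}: the set $\cK$ depends only on $n$, and the graph enters through linear functionals.

\section{Results}

\subsection{The Gaussian Gap for Sum-of-Squares}

\begin{theorem}\label{thm:main}
For all $\e\in(0,1/2)$, $\gamma>0$ and integers $q,\ell\ge2$, there is a regular graph $H$ with the following properties.
\begin{description}
\item[Completeness:] $H$ has a level-$\ell$ partition into $q$ equal parts with expansion at most $2\e$.
\item[Soundness:] Every nonempty vertex set $S$ satisfies
\begin{equation}\label{eq:profile}
 \Phi_H(S)\ \ge\ \Phi^*_\e(\mu(S))-\gamma .
\end{equation}
\end{description}
\end{theorem}

The corresponding conditional result is \cite[Theorem 3.5]{RST12}, whose error term is $\gamma/\mu(S)$. The bound \eqref{eq:profile} also covers arbitrarily small sets, so it controls the conductance. The next two corollaries follow directly from Fact~\ref{fact:profile}.

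\begin{corollary}[Conductance, \textsc{Balanced Separator}, \textsc{Min Bisection}]\label{cor:cheeger}
For every $\varphi\in(0,1)$ and every $\ell$, some graph of conductance at least $\sqrt\varphi/4$ has a level-$\ell$ bisection with expansion at most $\varphi$.
\end{corollary}

This is tight up to a factor of $8$. Already a level-$1$ bisection with expansion $\varphi$ bounds the spectral gap by $2\varphi$, and hence the conductance by $2\sqrt\varphi$.

\begin{corollary}[Small sets]\label{cor:sse}
For all $\e\in(0,1/2)$, $\delta=1/q$ and $\ell$, some graph has a level-$\ell$ partition into parts of volume $\delta$ with expansion at most $2\e$, while all its sets of volume at most $\delta$ have expansion $\Omega(\min\{1,\sqrt{\e\log(1/\delta)}\})$. If $\delta$ is small enough in terms of $\e$ alone, these sets have expansion at least $1-\e$.
\end{corollary}

\subsection{Unique Games and General Semidefinite Programs}

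The following consequences are proved in Appendix~\ref{app:further}.

\begin{corollary}[Unique games on small-set expanders]\label{cor:ug}
For all $\e,\gamma,q,\ell$ as in Theorem~\ref{thm:main}, there is a weighted system of equations $F(i)-F(j)=c_{ij}$ over $\Z_q$ whose constraint graph satisfies \eqref{eq:profile}, whose value is at most $q\Gamma_{1-\e}(1/q)+\gamma$, and whose level-$\ell$ value is at least $1-2\e$.
\end{corollary}

Here $q\Gamma_{1-\e}(1/q)\to0$ as $q\to\infty$. So the certificate assumed in \cite{BBK+21} cannot be replaced by small-set expansion alone.

\begin{corollary}[Polynomial-size relaxations]\label{cor:sdp}
Fix $\e\in(0,1/100]$, $q\ge2$, $\gamma>0$ and $c\in\mathbb N$, and let $n$ be large enough. For every semidefinite relaxation $\cK$ of size at most $n^c$, there are a graph $G$ on $[n]$ and a point $X\in\cK$ such that all sets of positive volume in $G$ satisfy \eqref{eq:profile}, and
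\[
 |\mu_G(X)-1/q|\le\gamma,\qquad |\mu_G^{(2)}(X)-1/q^2|\le\gamma,\qquad \partial_G(X)\le3\e/q .
\]
\end{corollary}

For $q=2$ and small $\gamma$, the relaxation thus accepts an almost balanced cut of expansion $O(\e)$ in a graph of conductance $\Omega(\sqrt\e)$.

\section{Warm-up: The Noisy Cube Modulo a Random Code}\label{sec:base}

\subsection{Outline}

Consider the quotient of a noisy hypercube whose characters are the words of a linear code $C$. Such quotients were studied by Khot and Naor \cite{KN06}. An $r$-dimensional subcode with small support gives a non-expanding set of volume $\delta=2^{-r}$, namely its annihilator. We choose $C$ at random, with parameters for which such subcodes are abundant in dimension $D$ and absent in dimension $r\gg D$. In this section we show that the top eigenspace is hypercontractive, with a constant that does not depend on $r$. In Section~\ref{sec:local} we show that low-degree polynomials cannot detect the absence of the subcode.

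This does not yet say anything about Cheeger's inequality. The volume $\delta$ shrinks as the degree grows, and the graph has very sparse balanced cuts. The reductions of \cite{RS10,RST12} change the scale by passing to tuples of about $1/\delta$ vertices and asking which entry lies in the small set. That question has degree about $1/\delta$, which is far more than $D$.

Section~\ref{sec:reduction} gets around this in two steps. First, we use many short tuples, each with its own independent pseudo-solution. Second, we replace the question by a Chebyshev polynomial of degree $O(\ell)$ in the number of entries that lie in the set. The polynomial is a valid probability only while this number is $O(\ell^2)$. That suffices, because reweighting by a polynomial of degree $s$ essentially cannot force more than $s$ entries into the set (Lemma~\ref{lem:rare}).

\subsection{The Base Graph}

The parameters are $\eta\in(0,1)$, positive integers $D$, $T$ and $r\ge2D+4$, and a large power of two $N$. Put
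\[
 \delta=2^{-r},\qquad d=2^{r-2D-4},\qquad w=2T\cdot2^r,\qquad m=2d\log_2N,\qquad \Omega=\F_2^r\times[N].
\]
We identify subsets of $\Omega$ with vectors in $\F_2^\Omega$, and extend a map $h\colon\Omega\to\F_2^m$ linearly to them. Let $C=\{\chi\subseteq\Omega: h(\chi)=0\}$, and let $C(K)$ be the space of words of $C$ contained in $K$.

\begin{lemma}\label{lem:hash}
For all large $N$ there is a map $h$ such that
\begin{align}
 \dim C(K)&\le|K|/d &&\text{for all $K\subseteq\Omega$ with }|K|\le2^{5w},\label{eq:sparse}\\
 \Big|\E_{i\in[N]}(-1)^{\ip{\lambda,h(u,i)}}\Big|&\le N^{-1/4}&&\text{for all $u\in\F_2^r$ and all nonzero }\lambda\in\F_2^m.\label{eq:bias}
\end{align}
\end{lemma}

\begin{proof}
Choose $h$ uniformly. A set $K$ of size $j\ge1$ violates \eqref{eq:sparse} only if $h$ vanishes on $\lfloor j/d\rfloor+1$ linearly independent subsets of $K$. This has probability at most $2^{j(j+1)}N^{-2j}$, and there are at most $(2^rN)^j$ such sets. By Hoeffding's inequality, each of the at most $2^rN^{2d}$ conditions in \eqref{eq:bias} fails with probability at most $2e^{-\sqrt N/2}$. Both union bounds tend to $0$.
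\end{proof}

Fix such an $h$. The \emph{base graph} $G$ has vertex set $V=\F_2^\Omega/C^\perp$, where $C^\perp=\{\ip{\lambda,h(\cdot)}:\lambda\in\F_2^m\}$. A step flips each coordinate independently with probability $(1-e^{-\eta\delta})/2$. The eigenfunctions of $G$ are the characters $v\mapsto(-1)^{\ip{\chi,v}}$ for $\chi\in C$, and the eigenvalues are $e^{-\eta\delta|\chi|}$.

\subsection{Hypercontractivity}

\begin{proposition}\label{prop:hyper}
There is a constant $B=B(T,D)$, independent of $r$ and $N$, such that $\norm f_4\le B\norm f_2$ for every $f\colon V\to\R$ whose Fourier support consists of words of weight at most $T2^r$.
\end{proposition}

The usual hypercontractive inequality gives a constant exponential in $T2^r$, because a word can be split in exponentially many ways. We show that few of these splittings matter. The choice of $K$ below is a closure argument in the style of \cite{Hru93}.

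\begin{proof}
Let $f_1,f_2,f_3\colon C\to\R_{\ge0}$ have unit $\ell_2$ norm and be supported on words of weight at most $w$. We show that
\begin{equation}\label{eq:trilinear}
 \sum_{\chi_1+\chi_2+\chi_3=0}f_1(\chi_1)f_2(\chi_2)f_3(\chi_3)\ \le\ B^2:=1+2\cdot2^{12w/d}.
\end{equation}
Note that $w/d=2^{2D+5}T$. Applied to the absolute Fourier coefficients of $f$, $f$ and $f^2$, this gives $\norm f_4^4\le B^2\norm f_2^2\norm f_4^2$, as required.

Each triple in \eqref{eq:trilinear} has the form $\chi_i=X_i\cup X_{i+1}$, with indices modulo $3$, for unique disjoint sets $X_1,X_2,X_3$. The three sets have the same image $y$ under $h$, which we call the \emph{value} of the triple. We will use twice that $\operatorname{tr}(F_1F_2F_3)\le\prod_i\norm{F_i}_F$ for the Frobenius norm.

\emph{Few values matter.} Let $F_i^y(X,X')=f_i(X\cup X')$ if $X,X'$ are disjoint and $h(X)=h(X')=y$, and let it be $0$ otherwise. The triples of value $y$ contribute at most $\prod_i\norm{F_i^y}_F$, and $\sum_y\norm{F^y_i}_F^2\le2^w$. Let $\mathcal Y=\{y:\norm{F_1^y}_F>2^{-w}\}$. Then $|\mathcal Y|\le2^{3w}$. By Cauchy--Schwarz, the triples with value outside $\mathcal Y$ contribute at most $1$ in total.

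\emph{A small set captures these values.} For $y\in\mathcal Y$ choose a set $X_y$ with $|X_y|\le w$ and $h(X_y)=y$. Let $K_0$ be the union of these sets. Among the sets $K\supseteq K_0$ of size at most $2^{5w}$, choose one that maximizes $\dim C(K)-2|K|/d$. By \eqref{eq:sparse} the maximum is at most $-|K|/d$, and it is at least $-2|K_0|/d$. Hence $|K|\le2|K_0|\le2^{5w}-w$. For a word $\chi$ of weight at most $w$, maximality now shows that the space
\[
 \mathcal L(\chi)=\{\chi'\setminus K:\chi'\in C(K\cup\chi)\}
\]
has dimension $\dim C(K\cup\chi)-\dim C(K)\le2w/d$. If $X\subseteq\chi$ and $h(X)=y\in\mathcal Y$, then $X+X_y\in C(K\cup\chi)$, and so $X\setminus K\in\mathcal L(\chi)$.

\emph{Most of $K$ can be deleted.} Edmonds' theorem \cite{Edm65} states that a matroid on $K$ has $d$ disjoint bases if $|J|\ge d\,(\operatorname{rk}K-\operatorname{rk}(K\setminus J))$ for all $J\subseteq K$. For the columns of a generator matrix of $C(K)$, the difference of ranks is $\dim C(J)$, so the condition is \eqref{eq:sparse}. We obtain $d$ disjoint sets $I\subseteq K$ such that restriction to each of them is injective on $C(K)$.

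Call a word \emph{good for $I$} if it has at most $6w/d$ elements in $I$. A word of weight at most $w$ fails to be good for at most $d/6$ of the sets. So for each triple, all three words are good for at least half of the sets. It remains to fix $I$ and bound by $2^{12w/d}$ the contribution of the good triples with value in $\mathcal Y$.

Let $\pi$ delete the coordinates in $K\setminus I$. This map is injective on $C$. Define $F_i(X,X')=f_i(\chi)$ if $X$ and $X'$ partition $\pi(\chi)$ for a good word $\chi$ of weight at most $w$ and $X\setminus K\in\mathcal L(\chi)$. Otherwise let $F_i(X,X')=0$. Each word accounts for at most $2^{6w/d}\cdot2^{2w/d}$ entries, so $\norm{F_i}_F\le2^{4w/d}$. Each good triple with value in $\mathcal Y$ appears in $\operatorname{tr}(F_1F_2F_3)$ as the term indexed by $(\pi X_1,\pi X_2,\pi X_3)$, and distinct triples give distinct terms. This proves \eqref{eq:trilinear}.
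\end{proof}

\section{Local Distributions for the Missing Subcode}\label{sec:local}

From now on, $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ with all other parameters fixed. They are uniform over all vertices and functions involved.

\paragraph{Local functions.}
For $z\in[N]^{\F_2^r}$ and $\alpha\in\F_2^r$, let
\[
 a_\alpha(z)=\{(u,z_u):\ip{u,\alpha}=1\}\subseteq\Omega .
\]
The map $\alpha\mapsto a_\alpha(z)$ is linear, and $|a_\alpha(z)|=2^{r-1}$ for $\alpha\ne0$. For a subspace $L\subseteq\F_2^r$, call $z$ \emph{$L$-valid} if $a_\alpha(z)\in C$ for all $\alpha\in L$. This depends only on $z_L:=(z_u)_{u\notin L^\perp}$. Let $\rho_L$ be $2^{m\dim L}$ times the indicator of $L$-validity.

An \emph{$L$-local function} is a real function of $z_L$, defined on the $L$-valid $z$. These functions form a Hilbert space $\cH_L$ with inner product $\E[\rho_Lfg]$, where $z$ is uniform.

\begin{lemma}\label{lem:consistent}
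If $L'\subseteq L$ and $\dim L\le D$, then $\E[\rho_L\mid z_{L'}]=(1+o(1))\,\rho_{L'}$.
\end{lemma}

\begin{proof}
Fourier expansion gives
\begin{equation}\label{eq:fourier}
 \rho_L(z)=\sum_\Lambda\ \prod_u(-1)^{\ip{\Lambda u,\,h(u,z_u)}},
\end{equation}
where $\Lambda$ ranges over the linear maps $\F_2^r\to\F_2^m$ that vanish on $L^\perp$. The maps that vanish on $L'^\perp$ contribute $\rho_{L'}$. Any other map is nonzero on at least half of $L'^\perp$, hence on at least $2^{r-D}$ of its points. By \eqref{eq:bias}, the conditional expectations of these other terms have total absolute value at most
\begin{equation}\label{eq:error}
 N^{2dD}\cdot N^{-2^{r-D}/4}=o(1).
\end{equation}
If $z$ is not $L'$-valid, both sides of the claim vanish. Otherwise $\rho_{L'}\ge1$.
\end{proof}

\paragraph{Formal sums.}
Consistency is only approximate, so we record the subspace that each local function belongs to. A \emph{formal sum} is a family $Q=(Q_L)$ in which $Q_L$ is $L$-local. Its degree is the largest $\dim L$ with $Q_L\ne0$. With the product $(QQ')_L=\sum_{L_1+L_2=L}Q_{L_1}Q'_{L_2}$, formal sums form a commutative algebra, and degrees are subadditive. In degree at most $D$ we define
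\[
 \cE[Q]=\sum_L\E[\rho_LQ_L],\qquad \norm Q^2=\sum_L\E[\rho_LQ_L^2].
\]
Note that $\cE[1]=1$. For $v\in V$, let $\sigma_{\alpha,v}$ be the function $(-1)^{\ip{a_\alpha(z),v}}$, placed at the subspace spanned by $\alpha$. It is well defined because $a_\alpha(z)\in C$ on its domain. The indicator of the small set that we wish to simulate is
\[
 x_v=\delta\sum_{\alpha\in\F_2^r}\sigma_{\alpha,v}.
\]

Call a polynomial \emph{bounded} if it has $O(1)$ terms with $O(1)$ coefficients. Lemma~\ref{lem:consistent} yields two rules, which hold whenever the degrees of the factors add up to at most $D$.
\begin{enumerate}
\item[(R1)] If $F$ is a bounded polynomial in the $\sigma_{\alpha,v}$, then $\norm{FQ}=O(\norm Q)$.
\item[(R2)] If $F$ is a bounded polynomial in the $x_v$ that vanishes on all $0/1$ inputs, then $\cE[FQ^2]=o(\norm Q^2)$.
\end{enumerate}
For (R2), write $F$ as a combination of multiples of the polynomials
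\[
 x_v^2-x_v=\delta^2\sum_{\alpha,\alpha'}(\sigma_{\alpha,v}\sigma_{\alpha',v}-\sigma_{\alpha+\alpha',v}).
\]
The two terms in each bracket are the same function, placed at nested subspaces.

\paragraph{Positivity.}
For linear systems, consistent local distributions lead to positivity through characters \cite{Gri01,Sch08}. Our constraints are not linear in $z$. Instead we use that the local conditional expectations almost commute.

\begin{lemma}\label{lem:psd}
Let $3s\le D$. For every $Q$ of degree at most $s$ there is a $Q'$ of degree at most $s$ with
\[
 \norm{Q'}=O(\norm Q),\qquad \norm{Q'}^2=\cE[Q^2]+o(\norm Q^2),\qquad \cE[(Q-Q')^2]=o(\norm Q^2).
\]
In particular, $\cE[Q^2]\ge-o(\norm Q^2)$.
\end{lemma}

\begin{proof}
List the $O(1)$ subspaces of dimension at most $s$ as $L_1,L_2,\dots$, and write $\cH_i$, $\rho_i$ for $\cH_{L_i}$, $\rho_{L_i}$. Define $\sK_{ij}\colon\cH_j\to\cH_i$ by $\ip{f,\sK_{ij}g}=\E[\rho_{L_i+L_j}fg]$. Then $\cE[Q^2]=\ip{Q,\sK Q}$. Also $\sK_{ii}=1$, $\sK_{ij}^*=\sK_{ji}$ and $\norm{\sK_{ij}}\le1+o(1)$. Put $\sE_{kj}=\sK_{kj}\sK_{jk}$, and write $\approx$ for equality up to $o(1)$ in norm. We claim that
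\begin{equation}\label{eq:commute}
 \sK_{ij}\sK_{jk}\approx\sK_{ik}\sE_{kj}.
\end{equation}

Let $g\in\cH_k$ be a unit vector, and let $z'$ consist of the coordinates shared by $z_{L_j}$ and $z_{L_k}$. Put $\bar g=\E[\rho_kg\mid z']/\E[\rho_k\mid z']$, with $0/0=0$. This function is both $L_j$-local and $L_k$-local. Its norm is at most $1$ in $\cH_k$, and so at most $1+o(1)$ in $\cH_j$ by Lemma~\ref{lem:consistent}. The same lemma gives $\sK_{ij}\bar g\approx\sK_{ik}\bar g$ for every $i$, since both pair with a unit vector $f\in\cH_i$ to $\E[\rho_{L_i+L_j+L_k}f\bar g]+o(1)$. In particular $\sK_{jk}\bar g\approx\bar g$ in $\cH_j$, and $\sK_{kj}\bar g\approx\bar g$ in $\cH_k$.

The function $\rho_{L_j+L_k}$ is a constant multiple of $\rho_j\rho_k$, and the coordinates of $z$ are independent. Therefore $\sK_{jk}g=\sK_{jk}\bar g\approx\bar g$, and so $\sE_{kj}g\approx\bar g$. Thus $\sK_{ij}\sK_{jk}g\approx\sK_{ij}\bar g\approx\sK_{ik}\bar g\approx\sK_{ik}\sE_{kj}g$, which is \eqref{eq:commute}.

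Exchanging $i$ and $k$ in \eqref{eq:commute} and taking adjoints gives $\sK_{ij}\sK_{jk}\approx\sE_{ij}\sK_{ik}$. Hence
\[
 \sE_{ij}\sK_{ik}\approx\sK_{ik}\sE_{kj}.
\]
It follows that $\sE_{ki}\sE_{kj}\approx\sK_{ki}\sE_{ij}\sK_{ik}$. The right side is self-adjoint, so $\sE_{ki}$ and $\sE_{kj}$ almost commute. The case $i=j$ of \eqref{eq:commute} gives $\sE_{kj}^2\approx\sE_{kj}$.

Now let $\sF_{kj}=\sE_{kj}\prod_{t<j}(1-\sE_{kt})$. Up to $o(1)$, these are orthogonal projections and $\sF_{ij}\sK_{ik}=\sK_{ik}\sF_{kj}$. Since $\sE_{kk}=1$, we also have $\sum_j\sF_{kj}\approx1$. Define $\sW_{jk}=\sK_{jk}\sF_{kj}$. By \eqref{eq:commute},
\[
 (\sK\sW)_{ik}\approx\sum_j\sK_{ik}\sF_{kj}\approx\sK_{ik},\qquad
 (\sW^*\sW)_{ik}\approx\sum_j\sF_{ij}\sK_{ik}\sF_{kj}\approx\sK_{ik}.
\]
So $Q'=\sW Q$ has the required properties.
\end{proof}

\paragraph{Few vertices can be forced into the set.}
Call a tuple $(v_1,\dots,v_R)\in V^R$ \emph{generic} if $|\E_i(-1)^{\tilde v(u,i)}|\le N^{-1/4}$ for every nonempty $J\subseteq[R]$, every representative $\tilde v\in\F_2^\Omega$ of $\sum_{j\in J}v_j$, and every $u$. The entries of a generic tuple are distinct, and its subtuples are generic. For fixed $R$, Hoeffding's inequality and $|C^\perp|\le N^{2d}$ show that a random tuple is generic with probability $1-o(1)$.

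\begin{lemma}\label{lem:rare}
Let $3(2s+1)\le D$, and let $(v_1,\dots,v_{s+1})$ be generic. Then for every $Q$ of degree at most $s$,
\[
 \cE[x_{v_1}\cdots x_{v_{s+1}}Q^2]\ \le\ 2^{2s(s+1)}\,\delta\;\cE[Q^2]+o(\norm Q^2).
\]
\end{lemma}

\begin{proof}
Let $X=x_{v_1}\cdots x_{v_{s+1}}$, and take $Q'$ from Lemma~\ref{lem:psd}. By that lemma, the form $\cE[Q_1Q_2]$ becomes positive semidefinite in degree $2s+1$ after adding $o(1)\ip{Q_1,Q_2}$. Cauchy--Schwarz for $Q-Q'$ and $X(Q+Q')$ then gives $\cE[XQ^2]=\cE[XQ'^2]+o(\norm Q^2)$. We expand
\[
 \cE[XQ'^2]=\delta^{s+1}\sum_{L_1,L_2}\ \sum_{\alpha_1,\dots,\alpha_{s+1}}\E\Big[\rho_{L'}\,Q'_{L_1}Q'_{L_2}\prod_j\sigma_{\alpha_j,v_j}\Big],
\]
where $L'$ is the span of $L=L_1+L_2$ and the $\alpha_j$. There are at most $2^{2s(s+1)}$ choices with all $\alpha_j\in L$, and each contributes at most $(1+o(1))\norm{Q'_{L_1}}\norm{Q'_{L_2}}$.

Suppose that some $\alpha_j\notin L$. Then $J(u)=\{j:\ip{u,\alpha_j}=1\}$ is nonempty for at least $2^{r-D}$ points $u\in L^\perp$. Fix representatives of the $v_j$ and expand $\rho_{L'}\prod_j\sigma_{\alpha_j,v_j}$ by \eqref{eq:fourier}. Each term is a product over $u$ of factors $(-1)^{\tilde v(u,z_u)}$, where $\tilde v$ is a representative of $\sum_{j\in J(u)}v_j$. By genericity and \eqref{eq:error}, the conditional expectation of the sum given $z_L$ has absolute value at most $o(1)\rho_L$. So this choice contributes $o(1)\norm{Q'_{L_1}}\norm{Q'_{L_2}}$.

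Finally, there are at most $\delta^{-s}$ subspaces of dimension at most $s$. Hence $(\sum_L\norm{Q'_L})^2\le\delta^{-s}\norm{Q'}^2=\delta^{-s}\cE[Q^2]+o(\norm Q^2)$.
\end{proof}

\section{Reduction to Sets of Constant Volume}\label{sec:reduction}

A \emph{marked vertex} is an element of $V\times\Z_q$, and a \emph{block} is an $R$-tuple of marked vertices. We let $G$ act on marked vertices without changing the mark. The graph $H$ has $k$-tuples of blocks as its vertices. A step of $H$ is the following process.

\begin{center}
\fbox{\begin{minipage}{0.9\linewidth}
\begin{enumerate}
\item Move each of the $kR$ marked vertices by an independent step of $G$.
\item Independently with probability $\e$, replace each of them by a uniformly random marked vertex.
\item Permute the entries of each block uniformly and independently.
\end{enumerate}
\end{minipage}}
\end{center}

Thus $H=\Pi\,(T_{1-\e}G)^{\otimes kR}$, where $\Pi$ averages over the permutations in step 3. The factors commute and are self-adjoint, so $H$ is a regular graph. The random permutations, and the rule used below of reading the label from the first block that offers one, come from \cite{RS10,RST12}.

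Given $\e$ and $\ell$, fix $\eta>0$ so small that $\e':=1-(1-\eta)^3(1-\e)$ satisfies $\e'/(1+\e')<\e$. Put
\begin{equation}\label{eq:params}
 b=10\ell+1,\qquad s=3\ell b,\qquad D=15\ell s .
\end{equation}

\subsection{Completeness}

We first construct a pseudo-distribution that gives each block a label in $\Z_q\cup\{\bot\}$. Ideally, a block with exactly one entry in the small set gets the mark of that entry, and a block with none gets $\bot$.

Since $b$ is odd, $\sin(b\phi)/\sin\phi$ is a polynomial of degree $(b-1)/2$ in $\sin^2\phi$. So there is a polynomial $p$ of that degree with
\[
 y\,p(y)^2=\sin^2\!\Big(b\arcsin\big(\sqrt y\,\sin\tfrac{\pi}{2b}\big)\Big).
\]
It satisfies $p(1)^2=1$. Because $s\le(2b/\pi)^2$, it also satisfies $0\le yp(y)^2\le1$ for $0\le y\le s$. This is the quadratic saving behind the approximate degree of OR \cite{NS94}.

For a block $A=((v_i,t_i))_{i\le R}$, let $Z_A=\sum_ix_{v_i}$, and define
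\[
 P_{A,t}=(1-\eta)\,p(Z_A)^2\sum_{i:\,t_i=t}x_{v_i}\quad(t\in\Z_q),\qquad
 P_{A,\bot}=1-(1-\eta)\,Z_A\,p(Z_A)^2 .
\]
These polynomials have degree at most $b$ and sum to $1$. A block is generic if $(v_1,\dots,v_R)$ is.

\begin{lemma}\label{lem:nonneg}
Let $r$ be large enough in terms of $\ell,R,\eta$. Let $F$ be a product of at most $2\ell$ polynomials $P_{A,t}$ with generic blocks $A$ and $t\in\Z_q\cup\{\bot\}$. Then $\cE[FQ^2]\ge-o(\norm Q^2)$ for all $Q$ of degree at most $\ell b$.
\end{lemma}

\begin{proof}
On $0/1$ inputs, a factor with $t\ne\bot$ equals $(1-\eta)\sum_{i:t_i=t}(x_{v_i}p(Z_A))^2$. By (R1) and (R2) we can absorb these squares into $Q$, which then has degree at most $s$. So assume that all factors have $t=\bot$.

The polynomial $F$ involves at most $2\ell R$ vertices. Call a set $I$ of them \emph{light} if it has at most $s$ vertices in each of the blocks, and \emph{heavy} otherwise. Light sets are closed under taking subsets, have size at most $2\ell s$, and satisfy $F(\one_I)\ge\eta^{2\ell}$. Write $x_I=\prod_{v\in I}x_v$. As in the decomposition theorem of \cite{KMN11}, for light $I$ put
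\[
 e_I=\sum_{I'\supseteq I,\ I'\text{ light}}(-1)^{|I'\setminus I|}\,x_{I'} .
\]
On light inputs, $e_I$ is the indicator of $I$. Hence the polynomial
\[
 W=F-\eta^{2\ell}-\sum_{I\text{ light}}\big(F(\one_I)-\eta^{2\ell}\big)\,e_I^2
\]
vanishes on all light inputs. Its multilinear form therefore contains only monomials $x_I$ with $I$ heavy and $|I|\le4\ell s$. The absolute values of their coefficients sum to at most some $c=c(\ell,R,\eta)$.

A heavy set $I$ contains a set $I_0$ of $s+1$ vertices from one block. Both $x_I$ and $x_{I_0}-x_I$ equal their squares on $0/1$ inputs. So (R2) and Lemmas~\ref{lem:psd} and~\ref{lem:rare} give, up to $o(\norm Q^2)$,
\[
 0\ \le\ \cE[x_IQ^2]\ \le\ \cE[x_{I_0}Q^2]\ \le\ 2^{2s(s+1)}\delta\,\cE[Q^2].
\]
All formal sums that are squared here have degree at most $(4\ell+1)s\le D/3$, and so do the $e_IQ$. We conclude that
\[
 \cE[FQ^2]\ \ge\ \big(\eta^{2\ell}-c\,2^{2s(s+1)}\delta\big)\,\cE[Q^2]-o(\norm Q^2).
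\]
The coefficient is positive for large $r$, and Lemma~\ref{lem:psd} finishes the proof.
\end{proof}

A pseudo-distribution must be exactly positive. Two small perturbations remove the error term. Let $\beta=\delta^2$, and let the numbers $g_\alpha$, for $\alpha\in\F_2^r$, be independent and uniform in $[1-\theta,1+\theta]$. Put
\[
 P'_{A,t}=(1-\beta)P_{A,t}+\frac\beta{q+1},\qquad x^g_v=\delta\sum_\alpha g_\alpha\sigma_{\alpha,v}.
\]

\begin{lemma}\label{lem:exact}
Let $r$ be as in Lemma~\ref{lem:nonneg}, let $\theta\in(0,\delta^2]$ be small enough, and let $N$ be large enough. Let $F$ be a product of at most $2\ell$ polynomials $P'_{A,t}$ with generic blocks. Then every real polynomial $Q$ of degree at most $\ell b$ in the variables $(x_v)_{v\in V}$ satisfies
\[
 \E_g\,\cE\big[F(x^g)\,Q(x^g)^2\big]\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
Write $Q^g=Q(x^g)$ and $c_1=\frac12(\beta/(q+1))^{2\ell}$. Expanding the product and using Lemma~\ref{lem:nonneg},
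\[
 \cE[F(x)(Q^g)^2]\ge2c_1\,\cE[(Q^g)^2]-o(\norm{Q^g}^2).
\]
The difference $F(x^g)-F(x)$ is a combination of products $\omega$ of at most $2\ell b$ factors $\sigma_{\alpha,v}$, with total coefficient $O(\theta)$. Each $\omega$ is a $\pm1$-valued local function. Lemma~\ref{lem:psd} applied to $(1\pm\omega)Q^g$, together with Lemma~\ref{lem:consistent}, gives $|\cE[\omega(Q^g)^2]|\le\cE[(Q^g)^2]+o(\norm{Q^g}^2)$. So for $\theta$ small enough, independently of $N$,
\begin{equation}\label{eq:margin}
 \cE[F(x^g)(Q^g)^2]\ge c_1\,\cE[(Q^g)^2]-o(\norm{Q^g}^2).
\end{equation}

Now write $Q^g=\sum_{\mathbf a}g^{\mathbf a}Q_{\mathbf a}$, where $g^{\mathbf a}$ ranges over the $O(1)$ monomials in $g$ of degree at most $\ell b$. Put $\nu=\sum_{\mathbf a}\norm{Q_{\mathbf a}}^2$, so that $\norm{Q^g}^2=O(\nu)$. Each $Q_{\mathbf a}$ is supported on a single subspace, the span of the $\alpha$ that occur in $\mathbf a$. Hence $\cE[Q_{\mathbf a}^2]=\norm{Q_{\mathbf a}}^2$.

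Distinct monomials are linearly independent functions of $g$. So the matrix $(\E g^{\mathbf a}g^{\mathbf a'})$ is $c_2$ times the identity plus a positive semidefinite matrix, for some $c_2>0$ independent of $N$. By Lemma~\ref{lem:psd}, $\E_g\cE[(Q^g)^2]\ge(c_2-o(1))\nu$. Averaging \eqref{eq:margin} over $g$ gives the lower bound $(c_1c_2-o(1))\nu\ge0$.
\end{proof}

\paragraph{Labels for blocks.}
Write $A+c$ for the block obtained from $A$ by adding $c\in\Z_q$ to all marks. Permutations and shifts together act freely on generic blocks. Choose a representative of each orbit.

For a function $f$ of the labels of the representatives, let $f[P']$ be its formal expectation when each representative $A$ independently receives the label $t$ with ``probability'' $P'_{A,t}$. If $f$ has degree $j$, then $f[P']$ is a polynomial of degree at most $jb$ in $x$, because $\sum_tP'_{A,t}=1$. Define
\[
 \pE_0f=\E_g\,\cE\big[f[P'](x^g)\big].
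\]
Then $\pE_01=1$. To check positivity, recall that $\sum_tP_t=1$ implies the identity
\[
 \sum_tP_tf(t)^2=\Big(\sum_tP_tf(t)\Big)^2+\frac12\sum_{t,t'}P_tP_{t'}\big(f(t)-f(t')\big)^2 .
\]
Apply it to each representative in turn. If $f$ has degree at most $\ell$, its differences in more than $\ell$ labels vanish. So $f^2[P']$ is a nonnegative combination of terms $FQ^2$ as in Lemma~\ref{lem:exact}, and $\pE_0$ is a level-$\ell$ pseudo-distribution.

Extend the labels $Y_A$ to all generic blocks by requiring invariance under permutations and $Y_{A+c}=Y_A+c$, where $\bot+c=\bot$. This agrees with the symmetry $P_{A+c,t+c}=P_{A,t}$. Give all other blocks the label $\bot$.

\begin{lemma}\label{lem:block}
Let $A$ be a uniformly random block, and let $A'$ be obtained from it by steps 1--3. Put $\pi_1=\E\,\pE_0\one[Y_A\ne\bot]$ and $\pi_2=\E\,\pE_0\one[Y_A=Y_{A'}\ne\bot]$. If $r$ and then $N$ are large enough, then $\pi_1\ge(1-\eta)R\delta/2$ and $\pi_2\ge(1-\e')\pi_1$.
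\end{lemma}

\begin{proof}
Write $O_*(\cdot)$ for bounds that depend only on $\ell,q,R$. The noise in a step of $G$ lies in any given coset of $C^\perp$ with probability at most $N^{2d}e^{-\Omega(N)}$. So with probability $1-o(1)$, the blocks $A$ and $A'$ are generic and lie in different orbits. Since $\beta,\theta\le\delta^2$, for large $N$ we have
\[
 \pi_1=\E\,\cE[1-P_{A,\bot}]+O_*(\delta^2),\qquad
 \pi_2=\E\sum_{t\in\Z_q}\cE[P_{A,t}P_{A',t}]+O_*(\delta^2).
\]
These polynomials are symmetric, so we may ignore step 3. Let $v_i,v_i'$ be the vertices of $A,A'$, and condition on the marks and on the set of replaced entries.

For every $z$ in the domain of $\sigma_{\alpha,v_i}\sigma_{\alpha',v'_i}$, the average of this function over $(v_i,v_i')$ is as follows. It is $1$ if $\alpha=\alpha'=0$. It is $e^{-\eta/2}$ if $\alpha=\alpha'\ne0$ and entry $i$ was not replaced. It is $0$ otherwise.

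These are the moments of $(-1)^{\ip{\alpha,y_i}+\ip{\alpha',y'_i}}$ in the following true experiment. Choose $y_i\in\F_2^r$ uniformly. If entry $i$ was not replaced, let $y_i'=y_i$ with probability $e^{-\eta/2}$. In all other cases choose $y_i'$ uniformly. Different entries are independent, and $\E\rho_L=1+o(1)$. So up to $o(1)$ we may evaluate both expectations in this experiment, with $x_{v_i}=\one[y_i=0]$ and $x_{v'_i}=\one[y'_i=0]$.

The event that two or more indices $i$ have $y_i=0$ or $y'_i=0$ contributes $O_*(\delta^2)$. Therefore
\[
 \pi_1=(1-\eta)R\delta+O_*(\delta^2),\qquad \pi_2\ge(1-\eta)^2(1-\e)e^{-\eta/2}R\delta-O_*(\delta^2).
\]
The claim follows for small $\delta$, since $(1-\eta)(1-\e)e^{-\eta/2}>1-\e'$.
\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
For every $R$, if $r$, $k$ and $N$ are chosen large enough in this order, then $H$ has a level-$\ell$ partition into $q$ equal parts with expansion at most $2\e$.
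\end{lemma}

\begin{proof}
Take the tensor product of $k$ copies of $\pE_0$, with labelings $Y^1,\dots,Y^k$. Label the vertex $(A_1,\dots,A_k)$ by the first of $Y^1_{A_1},\dots,Y^k_{A_k}$ that differs from $\bot$. If there is none, use the first mark of $A_1$.

A function of $\ell$ labels of $H$ depends on at most $\ell$ labels in each copy, and a tensor product of positive semidefinite forms is positive semidefinite. So this defines a level-$\ell$ pseudo-distribution. Adding $c$ to all marks adds $c$ to the label. Hence every part has volume exactly $1/q$, identically in $Y^1,\dots,Y^k$.

For a random edge of $H$, the $k$ pairs of block labels are independent. In each pair, the labels are equal and different from $\bot$ with probability $\pi_2$, and they are not both $\bot$ with probability at most $2\pi_1-\pi_2$. So the two endpoints get the same label with probability at least
\[
 \big(1-(1-\pi_2)^k\big)\frac{\pi_2}{2\pi_1-\pi_2}\ \ge\ \big(1-(1-\pi_2)^k\big)\frac{1-\e'}{1+\e'} .
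\]
By Lemma~\ref{lem:block}, $\pi_2$ is bounded below independently of $N$. By the choice of $\eta$, the right side is at least $1-2\e$ for large $k$. Finally, add one uniformly random element of $\Z_q$ to all labels. Then each part has $\pE\,\partial_H(S_t)\le2\e/q$.
\end{proof}

\subsection{Soundness}

A function that is symmetric within blocks has no influential coordinate. Together with Proposition~\ref{prop:hyper}, this lets us apply the invariance principle of Mossel, O'Donnell and Oleszkiewicz \cite{MOO10}. We include the argument, since it is essential that no constant depends on $r$, $k$ or $N$.

Let $\cW_T$ be the space of mean-zero functions on $V\times\Z_q$ whose Fourier expansion in $v$ uses only words of weight at most $T2^r$. By Proposition~\ref{prop:hyper}, $\norm\phi_4\le B_1\norm\phi_2$ on $\cW_T$, where $B_1=2q^{1/4}B$. The same bound holds for linear forms in Gaussians.

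Let $\cP_{\Delta,T}$ be the space of $\Pi$-invariant functions spanned by products of at most $\Delta$ functions from $\cW_T$ on distinct coordinates. Fix an orthonormal basis of $\cW_T$. For $Q\in\cP_{\Delta,T}$, let $Q^*$ be obtained by replacing the basis functions on all coordinates by independent standard Gaussians.

\begin{lemma}\label{lem:invariance}
If $Q\in\cP_{\Delta,T}$ and $\Psi\colon\R\to\R$ has a $1$-Lipschitz second derivative, then
\[
 |\E\Psi(Q)-\E\Psi(Q^*)|\le(2B_1)^{3\Delta}\Delta^{3/2}R^{-1/2}\norm Q_2^3 .
\]
\end{lemma}

\begin{proof}
If $\E\phi=0$ and $a\in\R$, then $\E(a+\phi)^4\le a^4+8a^2\norm\phi_4^2+3\norm\phi_4^4$. Hence $\norm{a+\phi}_4^2\le a^2+4\norm\phi_4^2$. By induction on the coordinates and Minkowski's inequality, every multilinear polynomial of degree at most $\Delta$, in any mixture of original and Gaussian coordinates, satisfies $\norm\cdot_4\le(2B_1)^\Delta\norm\cdot_2$.

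Let $\tau_i$ be the squared norm of the part of $Q$ that involves coordinate $i$. Then $\sum_i\tau_i\le\Delta\norm Q_2^2$, and symmetry gives $\tau_i\le\Delta\norm Q_2^2/R$. Replace the coordinates one at a time. First and second moments agree, so by Taylor's theorem the $i$-th replacement changes $\E\Psi$ by at most $(2B_1)^{3\Delta}\tau_i^{3/2}$. Summing over $i$ gives the claim.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
There are $T$ and $R$, depending only on $\e,\gamma,q,\eta,D$, such that $H$ satisfies \eqref{eq:profile} for all $r$ and $k$ and all $h$ as in Lemma~\ref{lem:hash}.
\end{lemma}

\begin{proof}
Let $f=\one_S$ and $\mu=\mu(S)$. We must show that $\ip{f,Hf}\le\Gamma_{1-\e}(\mu)+\gamma\mu$.

\emph{Small sets.} Choose $\Delta_0$ and $T_0$ such that $(1-\e)^{\Delta_0}$ and $e^{-\eta T_0}$ are at most $\gamma/2$. The space $\cP_{\Delta_0,T_0}$ is invariant under $H$, and the eigenvalues of $H$ on its orthogonal complement are at most $\gamma/2$. Let $Q$ be the projection of $f$ onto this space. Gaussian hypercontractivity gives $\norm{Q^*}_3\le2^{\Delta_0/2}\norm Q_2$. For large $R$, Lemma~\ref{lem:invariance} with $\Psi(y)=|y|^3/6$ then gives $\norm Q_3\le2^{\Delta_0}\norm Q_2$. So
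\[
 \norm Q_2^2=\ip{f,Q}\le\mu^{2/3}2^{\Delta_0}\norm Q_2,\qquad\text{and hence}\qquad
 \ip{f,Hf}\le4^{\Delta_0}\mu^{4/3}+\gamma\mu/2 .
\]
This is at most $\gamma\mu$ when $\mu\le\mu_0:=(4^{-\Delta_0}\gamma/2)^3$.

\emph{Large sets.} It remains to prove that $\ip{f,Hf}\le\Gamma_{1-\e}(\mu)+\gamma\mu_0$. Write $1-\e=\rho\kappa^2$ with $\rho,\kappa\in(0,1)$, and let $f'=(T_\kappa G^{1/2})^{\otimes kR}\Pi f$. The operator $G^{1/2}$ is the base graph with $\eta/2$ in place of $\eta$. So $f'$ takes values in $[0,1]$ and has mean $\mu$, and $\ip{f,Hf}=\ip{f',T_\rho^{\otimes kR}f'}$.

Given $\xi>0$, choose $\Delta$ and $T\ge T_0$ such that $\kappa^{2\Delta}$ and $e^{-\eta T}$ are at most $\xi$. The projection $Q$ of $f'$ onto $\cP_{\Delta,T}$ satisfies $\norm{f'-Q}_2^2\le\xi$. Therefore
\[
 \ip{f,Hf}\le\ip{Q,T_\rho^{\otimes kR}Q}+\xi=\ip{Q^*,U_\rho Q^*}+\xi .
\]
Let $\zeta(y)$ be the squared distance from $y$ to $[0,1]$, so that $\E\zeta(Q)\le\xi$. Convolution with an even bump function of width $\lambda$ changes $\zeta$ by at most $\lambda^2$, and makes its third derivative at most a constant times $1/\lambda$. So Lemma~\ref{lem:invariance} gives $\E\zeta(Q^*)\le2\xi$ for large $R$. Thus $Q^*$ is within $\sqrt{2\xi}$ in $L_2$ of a $[0,1]$-valued function, whose mean $\mu'$ is within $\sqrt{2\xi}$ of $\mu$. By Borell's theorem,
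\[
 \ip{f,Hf}\le\Gamma_\rho(\mu')+2\sqrt{2\xi}+\xi .
\]
The function $\Gamma_\rho(\mu)$ is uniformly continuous in $(\rho,\mu)$. So it suffices to take $\kappa$ close to $1$ and $\xi$ small, in terms of $\e$ and $\gamma\mu_0$.
\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eta$ and $b,s,D$ as in \eqref{eq:params} and the sentence before it. Lemma~\ref{lem:sound} provides $T$ and $R$. This choice does not involve $r$, because the constant in Proposition~\ref{prop:hyper} does not. Next choose $r\ge2D+4$ large enough for Lemmas~\ref{lem:nonneg} and~\ref{lem:block}. Then choose $\theta$ for Lemma~\ref{lem:exact} and $k$ for Lemma~\ref{lem:complete}. Finally, take $N$ large enough for all these lemmas and for Lemma~\ref{lem:hash}. The two properties of $H$ are Lemmas~\ref{lem:complete} and~\ref{lem:sound}.
\end{proof}

\appendix

\section{Further Proofs}\label{app:further}

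\subsection{Unique Games on Small-Set Expanders}

\begin{proof}[Proof of Corollary~\ref{cor:ug}]
We pass to a quotient, as in \cite{RST12}. Shifting all marks is a free action of $\Z_q$ on $H$ by automorphisms. Choose a representative of each orbit. For each edge between $i+c$ and $j+c'$, with $i,j$ representatives, write the equation $F(i)-c=F(j)-c'$.

A set of orbits has the same volume and expansion as its preimage in $H$, so the constraint graph satisfies \eqref{eq:profile}. An assignment $F$ defines the set $S_F=\{i+F(i)\}$ of volume $1/q$, and it satisfies exactly a $1-\Phi_H(S_F)$ fraction of the equations. This bounds the value. The labelings in Lemma~\ref{lem:complete} satisfy $Y(i+c)=Y(i)+c$. So $F=-Y$ satisfies the equation of an edge exactly when its endpoints have the same label, and the level-$\ell$ value is at least $1-2\e$.
\end{proof}

\subsection{Relaxations of Polynomial Size}

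The \emph{psd rank} of a nonnegative matrix is the least $s$ such that its entries can be written as $\operatorname{tr}(U_iW_j)$ with $s\times s$ positive semidefinite matrices $U_i,W_j$. We use two known results.

\begin{theorem}[\cite{LRS15}]\label{thm:lrs}
Suppose that $f\colon\{0,1\}^{n_0}\to\R_{\ge0}$ is not a sum of squares of functions of degree at most $\ell$. Consider the matrix with entries $f(x_I)$, indexed by sets $I\subseteq[n]$ of size $n_0$ and by $x\in\{0,1\}^n$. For $n\ge2n_0$, its psd rank is at least $c_f\,(n/\log n)^{(\ell-1)/2}$, where $c_f>0$ depends only on $f$.
\end{theorem}

\begin{fact}[\cite{GPT13,LRS15}]\label{fact:factor}
If affine functions $f_i$ are nonnegative on a semidefinite relaxation $\cK$ of size $s$, and $X_j\in\cK$, then the matrix $(f_i(X_j))$ has psd rank at most $s+1$.
\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:sdp}]
We may assume that $\gamma\le\e$ and $c\ge1$. Add to $\cK$ the constraints that $X$ is symmetric and $X\succeq\operatorname{diag}(X)\operatorname{diag}(X)^{\mathsf T}$. This increases the size by $n+1$. It ensures that $\partial_G(X)\ge0$ and $\mu^{(2)}_G(X)\ge\mu_G(X)^2$ for every graph $G$.

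Let $H$ be the graph of Theorem~\ref{thm:main} for $\ell=2c+3$, and let $n_0$ be its number of vertices. For a large constant $M$, define
\[
 f_G(X)=\partial_G(X)-\frac{3\e}q+M\Big(\mu^{(2)}_G(X)-\frac2q\,\mu_G(X)+\frac1{q^2}\Big),
\]
and let $f(x)=f_H(xx^{\mathsf T})$. By Fact~\ref{fact:profile} and $\e\le1/100$, sets of volume $1/q$ in $H$ have expansion at least $4\e-\gamma\ge3\e$. For all other sets the bracket is at least $(qn_0)^{-2}$. So $f\ge0$ on $\{0,1\}^{n_0}$ when $M$ is large. On the other hand, the level-$\ell$ partition has $\pE f(\one_{S_0})\le-\e/q$. Thus $f$ is not a sum of squares of functions of degree at most $\ell$.

For each $I\subseteq[n]$ of size $n_0$, let $G_I$ be the copy of $H$ on $I$. If every $f_{G_I}$ were nonnegative on $\cK$, then Theorem~\ref{thm:lrs} and Fact~\ref{fact:factor} would give $c_f(n/\log n)^{c+1}\le n^c+n+2$, which is false for large $n$. So $f_G(X)<0$ for some $G=G_I$ and some $X\in\cK$.

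The bracket equals $(\mu_G^{(2)}(X)-\mu_G(X)^2)+(\mu_G(X)-1/q)^2$, a sum of two nonnegative terms. Hence $\partial_G(X)\le3\e/q$, and both terms are at most $1/M$. For large $M$ this gives the two remaining bounds.
\end{proof}

\end{document}
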